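\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newcommand{\pf}{\noindent{\it Proof:\ \ }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1:}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\spn}{\mathrm{span}}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
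{\LARGE Cusps of quaternionic K\"ahler manifolds\\[.3em] and the supergravity c-map}\\[1.5em]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Consider an end of finite volume and bounded curvature of a quaternionic K\"ahler manifold of negative scalar curvature. We prove that almost every limit of its local geometry at infinity is either quaternionic hyperbolic or in the image of the supergravity c-map. No symmetry is assumed. The proof rests on a structure theorem for such ends in arbitrary Einstein manifolds of negative scalar curvature. We also prove that a complete simply connected quaternionic K\"ahler manifold of negative scalar curvature, with a non-discrete and cocompact isometry group, is the quaternionic hyperbolic space or the c-map image of a complete projective special K\"ahler manifold.
\end{abstract}

\section*{Introduction}
The supergravity c-map of Ferrara and Sabharwal \cite{FS} turns a projective special K\"ahler manifold of real dimension $2n-2$ into a quaternionic K\"ahler manifold of dimension $4n$. Alekseevsky, Cort\'es and Mohaupt \cite{ACM} proposed to derive it from the rigid c-map by conification, and this was achieved in \cite{ACDM}. The c-map preserves completeness \cite{CHM}. It has become a main tool in the search for complete quaternionic K\"ahler manifolds of finite volume which are not locally symmetric. No such manifold is known, see \cite{CGR}, but the construction and its one-loop deformation yield \emph{ends} of finite volume in every dimension \cite{CRT,C2}.

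This paper is about the converse question: does finite volume force the c-map to appear?
\[
\left\{\begin{array}{c}\mbox{projective special}\\ \mbox{K\"ahler geometry}\end{array}\right\}
\quad
\begin{array}{c}\xrightarrow{\qquad\mbox{\scriptsize c-map}\qquad}\\[-.6em]
\xleftarrow[\ \mbox{\scriptsize limit at infinity}\ ]{}\end{array}
\quad
\left\{\begin{array}{c}\mbox{quaternionic K\"ahler}\\ \mbox{ends of finite volume}\end{array}\right\}
\]
String theory suggests that it does. There the c-map describes a hypermultiplet moduli space at weak string coupling, and limits at infinite distance are expected to admit a weakly coupled description \cite{LLW,BMW}. For vector multiplets, such limits are governed by Schmid's nilpotent orbit theorem \cite{S}. A general quaternionic K\"ahler manifold comes with neither a period map nor a Killing field, so both have to be produced by the limit.

Our main result, Theorem \ref{mainThm}, answers the question in all dimensions for ends of bounded curvature. Almost every limit at infinity is locally a c-map space or the quaternionic hyperbolic space $\bH H^n$. Here ``almost every'' refers to the time spent by a Brownian path on its way from far out in the end to a fixed compact set.

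The closest earlier work is that of B\"ohm and Lafuente \cite{BL} on the Alekseevsky conjecture. They consider a negative Einstein manifold with a cocompact isometric action of a connected Lie group, with one orbit type, and prove that the nilradical acts polarly. From them we take the weighted volume of nilpotent orbits, which is based on work of Lauret \cite{L}, and the idea of playing its Laplacian against Bochner's formula. An end of finite volume need not carry any group action, and its limits need not be cocompact. In Theorem \ref{EinsteinThm} we nevertheless obtain the corresponding rigidity, for all negative Einstein manifolds. The nilpotent symmetry is supplied by collapsing theory \cite{F}, and compactness is replaced by an estimate for the Green function. Integrating Bochner's formula against a limit measure is an idea we know from Ledrappier and Wang \cite{LW}.

In Section \ref{QKSec} we determine the resulting models in the quaternionic K\"ahler case. Unless the model is $\bH H^n$, it has a Killing field whose length is $\sqrt8$ times that of its moment map. This identity plays the role of the equation $D_ZZ=J_1Z$ found for the rigid c-map in \cite{ACM}, and we reconstruct the special K\"ahler manifold from it.

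The same method describes the quaternionic K\"ahler manifolds with non-discrete cocompact isometry group, see Theorem \ref{cocompactThm}. For homogeneous manifolds this is known, by combining \cite{BL} with the classification in \cite{A,Ce,dWVP,C1}. Our proof needs neither transitivity nor that classification.

We do not settle the existence problem for manifolds of finite volume. Nor do we obtain a rate of convergence, or show that \emph{every} limit has the stated form.

\section{Cusps of Einstein manifolds}
In this section $(M,g)$ is connected, of dimension $d$, and $\mathrm{Ric}=-\Lambda g$ with $\Lambda>0$. We write $\Delta=\mathrm{tr}\,\n^2$. For a Killing field $K$ we put $A_K=\n K$, so that $\n_XA_K=R(X,K)$. Einstein metrics are real analytic \cite{B}. Hence local Killing fields are analytic and extend over simply connected manifolds \cite{N}.

Let $\fn\neq0$ be a real nilpotent Lie algebra. A basis $(K_i)$ and real weights $(w_i)$ define a filtration $\fn_s=\spn\{K_i\mid w_i\ge s\}$, to which the basis is said to be \emph{adapted}. The filtration is \emph{compatible} if $[\fn_s,\fn_{s'}]\subset\fn_{s+s'}$. The next lemma restates known facts from \cite{L,BL}.

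\begin{Lem}\label{filtLem}
Exactly one compatible filtration minimises $\sum(w_i-1)^2$. Its weights are positive and $b:=\sum w_i=\sum w_i^2$. Every automorphism $\sigma$ of $\fn$ preserves it and satisfies
\[ \sum_w (w-1)\log|\det(\sigma|_{\fn_w/\fn_{>w}})|=0 .\]
\end{Lem}

\pf In a fixed basis, compatibility means that $w_i\ge w_j+w_k$ whenever $K_i$ occurs in $[K_j,K_k]$. Only finitely many closed convex cones arise in this way, so the minimum exists. Two filtrations have a common adapted basis, so it is unique by strict convexity. Rescaling the weights gives $\sum w_i=\sum w_i^2$.

The hyperbolic Jordan factor of $\sigma$ is $\exp D$, for a derivation $D$ which is diagonal in some adapted basis, with real eigenvalues $D_i$. The weights $w_i+sD_i$ are compatible for all $s\in\R$. Hence $\sum(w_i-1)D_i=0$, which is the last assertion.

If $\fn$ is abelian, all weights are $1$. Otherwise they are the eigenvalues of $\mathrm{Id}+\beta_0/|\beta_0|^2$, where $\beta_0$ labels the stratum of the Lie bracket, and this endomorphism is positive definite by \cite[Section 2]{L}.\qed

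We always use this filtration. Its terms are ideals, and the last non-zero one is central. In each dimension only finitely many systems of weights occur. For a scalar product $h$ on $\fn$ and an adapted basis we put
\[ \varphi(h)=\log\Big|\bigwedge_iK_i\Big|_h,\qquad
\psi(h)=\int_0^\infty\log\Big|\bigwedge_{w_i\ge s}K_i\Big|_h\,ds .\]
A change of basis adds constants to $\varphi$ and $\psi$. The filtration depends semialgebraically on the bracket. We may therefore choose semialgebraically, for each isomorphism class, one system of structure constants of an adapted basis. If we use only bases with these structure constants, then Lemma \ref{filtLem} shows that $\psi-\varphi$ is a well defined Borel function of the metric Lie algebra $(\fn,h)$.

Now let $\fn$ consist of Killing fields on $M$. A point is \emph{free} if no non-zero element of $\fn$ vanishes there. Points with orbits of maximal dimension are free. Indeed, if $K$ vanishes at such a point, then $A_K$ is zero on the normal space of the orbit, and both nilpotent and skew-symmetric on its tangent space. So the other points form a proper analytic subset.

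On the free set we write $TM=\cV\oplus\cH$, where $\cV$ is spanned by $\fn$ and $\cH=\cV^\perp$. Each free point defines a scalar product on $\fn$, so $\psi$ becomes a function on the free set. Let $(K_i)$ be adapted and orthonormal at a given point. There we define $c_{jki}=\la[K_j,K_k],K_i\ra$, and an endomorphism $\beta$ by $\beta K_i=w_iK_i$ and $\beta|_\cH=0$. Thus $\mathrm{tr}\,\beta=|\beta|^2=b$.

\begin{Lem}\label{psiLem}
On the free set,
\begin{align}
\Delta\psi-\Lambda b={}&\frac14\sum_{i,j,k}(w_i-w_j-w_k)c_{jki}^2
+2\sum_{w_j<w_i}(w_i-w_j)\big|(A_{K_i}K_j)^\cH\big|^2\nonumber\\
&+\sum_iw_i\big|A_{K_i}|_{\cH\times\cH}\big|^2\ \ge\ 0.\label{psiEq}
\end{align}
For every $\fn$-invariant function $f$ we have $\la\n\psi,\n f\ra=\la\beta,\n^2f\ra$.
\end{Lem}

\pf Let $\varphi_s=\log|\bigwedge_{w_i\ge s}K_i|$, and let $i,j,k$ run over the indices of weight at least $s$. Differentiating the Gram determinant and using $\Delta K=\Lambda K$ gives
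\[ \Delta\varphi_s=\Lambda\dim\fn_s+\sum_i|A_{K_i}|^2-\frac12\sum_{i,j}\big|d\la K_i,K_j\ra\big|^2 .\]
For $X\perp\fn_s$ the expression $\la A_{K_i}X,K_j\ra$ is symmetric in $i,j$, so its contributions to the two sums cancel. For Killing fields the Koszul formula reads
\begin{equation}\label{KoszulEq}
2\la\n_XY,Z\ra=\la[X,Y],Z\ra+\la[X,Z],Y\ra+\la[Y,Z],X\ra .
\end{equation}
As the Killing form of $\fn_s$ vanishes, the components along $\fn_s$ contribute $(\frac34-1)\sum c_{jki}^2$. Thus
\[ \Delta\varphi_s=\Lambda\dim\fn_s-\frac14\sum_{i,j,k}c_{jki}^2+\sum_i\big|A_{K_i}|_{\fn_s^\perp\times\fn_s^\perp}\big|^2 .\]
If instead $w_j,w_k<s\le w_i$, then $\la A_{K_i}K_j,K_k\ra=\frac12c_{jki}$. Integration over $s$ now yields (\ref{psiEq}). Finally, $\n^2f(K_i,K_i)=\la A_{K_i}\n f,K_i\ra$, and the sum of these terms over $w_i\ge s$ is $\la\n\varphi_s,\n f\ra$.\qed

\begin{Def}
A {\sf cusp model} is a connected, possibly incomplete, manifold with $\mathrm{Ric}=-\Lambda g$, together with a nilpotent algebra $\fn\ne0$ of Killing fields for which all points are free, and an $\fn$-invariant function $f$, such that
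\[ \Delta f=|\n f|^2,\qquad \n^2f=\Lambda\beta,\qquad\Delta\psi=\Lambda b .\]
\end{Def}
In a cusp model $|\n f|^2=\Lambda b$, and all terms on the right of (\ref{psiEq}) vanish. So $\beta$ is a derivation of $\fn$ and $\cH$ is integrable. The leaves of $\cH$ are totally geodesic, and $\n f$ is parallel along them.

\begin{Def}
A {\sf cusp} is a connected non-compact Riemannian manifold with compact, possibly empty, boundary, which is complete as a metric space and has finite volume and bounded curvature.
\end{Def}
We assume nothing about the topology. A cusp can be a whole manifold of finite volume or a single end of a larger manifold.

Let $M$ be an Einstein cusp. Let $M_0$ be a large compact smooth domain containing the $1$-neighbourhood of $\partial M$, to be fixed in Claim 2 below, and put $E=M\setminus M_0$. All derivatives of the curvature are bounded on $E$. Let $\bB_r\subset\R^d$ be the ball of radius $r$. Fix $\e>0$ so small that, for every orthonormal frame $e$ over $E$, the tensor $g_e=\exp_e^*g$ is a nearly Euclidean metric on $\bB_{1000\e}$. The restrictions of the $g_e$ to $\bB_{50\e}$ form a precompact set in $C^\infty$. Their accumulation points, as $e$ tends to infinity, are the \emph{limits} of $M$.

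Let $G_x$ be the minimal positive Dirichlet Green function of $E$ with pole $x$, extended by zero to the other components. Choose a point according to the probability measure
\[ p_x=G_x\,d\vol\Big/\int_EG_x\,d\vol, \]
choose a frame $e$ there uniformly, and form $g_e$. A property holds for \emph{almost every limit} if it holds almost surely for every weak accumulation point of the laws of $g_e$ as $x\to\infty$. Then, for all $k$ and $\delta$, the $p_x$-probability that $g_e$ is $\delta$-close in $C^k(\bB_\e)$ to a metric with this property tends to $1$. The proof below shows that these accumulation points are supported on limits of $M$.

\begin{Th}\label{EinsteinThm}
Almost every limit of an Einstein cusp of negative scalar curvature is a cusp model in a neighbourhood of the origin.
\end{Th}

\pf The letters $c,C$ denote positive constants which depend only on $M$ and on the fixed choices.

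We first record the short loops. For a frame $e$ at $x$, let $\Gamma_e$ be the set of isometric embeddings $\gamma:\bB_{10\e}\to\bB_{20\e}$ with $\exp_e\circ\gamma=\exp_e$ and $|\gamma(0)|<10\e$. We identify $\gamma$ with its $1$-jet at $0$. Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\e]$ and to $0$ on $[2\e,\infty)$, and put
\[ N(x)=\sum_{\gamma\in\Gamma_e}\chi(|\gamma(0)|)\ge1,\qquad \nu_e=\frac1{N(x)}\sum_{\gamma\in\Gamma_e}\delta_\gamma .\]
Counting preimages under $\exp_e$ gives
\begin{equation}\label{countEq}
c\le N(x)\,\vol B(x,\e)\le\#\Gamma_e\cdot\vol B(x,\e)\le C .
\end{equation}
So the measures $\nu_e$ have bounded mass, and $N\to\infty$ at infinity. For $|y|<\e$,
\begin{equation}\label{NEq}
N(\exp_ey)/N(x)=\int\chi(\mathrm{dist}(y,\gamma y))\,d\nu_e(\gamma).
\end{equation}
In particular, $\n\log N$ is bounded.

Suppose we are given Lipschitz functions $\theta_j\ge0$ whose supports tend to infinity, and positive harmonic functions $u_j=e^{-f_j}$ on the $100\e$-neighbourhoods of these supports, such that
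\begin{equation}\label{thetaEq}
\int\theta_ju_j=1,\qquad\int|\n\theta_j|u_j\to0 .
\end{equation}
To a frame $e$ at $x\in\mathrm{supp}\,\theta_j$ we assign the triple $(g_e,\nu_e,f_j\circ\exp_e-f_j(x))$. By the Harnack inequality and elliptic estimates, these triples lie in a compact metrisable space. Here we use the $C^\infty$-topology on $\bB_{50\e}$ and the vague topology for measures. Push forward $\theta_ju_j\,d\vol$, with the uniform measure on frames, and let $m$ be a weak limit.

The probability measure $m$ is $\mathrm O(d)$-invariant and is supported on limit triples $(g,\nu,f)$. By \cite[Section 3]{F}, the sets $\Gamma_e$ subconverge to a Lie group germ of isometries with nilpotent Lie algebra $\fn$. We have $\fn\ne0$, since $N\to\infty$. The function $f$ is $\fn$-invariant. The measure $\nu$ is invariant under left translations, and by packing it charges every neighbourhood of the identity. So near the identity it is a Haar measure, and it determines $\fn$ in a Borel way. We define $N$ on a limit triple by the right-hand side of (\ref{NEq}). In integrals over $m$, all quantities are evaluated at the origin.

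\claim1 The origin is almost surely free, and
\begin{gather}
\int\Delta\psi\,dm\le\int\la\beta,\n^2f\ra\,dm=-\int\la\n\log N,\n f\ra\,dm,\label{driftEq}\\
\int|\n^2f|^2dm=\Lambda\int|\n f|^2dm.\label{BochnerEq}
\end{gather}

For $|s|<\e$, let $\tau_s$ recentre a triple at $se_1$, using the parallel frame. We renormalise $\nu$ and $f$, and restrict the result to $\bB_{25\e}$ and to $|\gamma(0)|<5\e$. This map is continuous. The geodesic flow preserves the volume of the frame bundle of $M$. Hence (\ref{thetaEq}) gives
\begin{equation}\label{quasiEq}
\int(F\circ\tau_s)\,e^{-f(se_1)}\,dm=\int F\circ\tau_0\,dm
\end{equation}
for continuous $F$, and therefore for all bounded Borel $F$.

Call a set, function or vector field on $\bB_\e$ \emph{natural} if its value at each point is a fixed Borel function of the recentred triple, equivariant in the frame. Averaging (\ref{quasiEq}) over $s$ and $\mathrm O(d)$ shows that a natural set almost surely misses the origin if and only if it almost surely has Lebesgue measure zero. This applies to the set of points which are not free.

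Next let $Y$ be a natural $C^1$ vector field with $|Y|+|\n Y|$ uniformly bounded. Take $F=\la Y,e_1\ra$, differentiate at $s=0$ and average over $\mathrm O(d)$. The result is
\begin{equation}\label{divEq}
\int(\mathrm{div}\,Y-\la\n f,Y\ra)\,dm=0 .
\end{equation}
Since $\Delta f=|\n f|^2$, the choice $Y=F\,\n f$ gives
\begin{equation}\label{cobEq}
\int\la\n F,\n f\ra\,dm=0
\end{equation}
for natural $F$ with $|F|+|\n F|$ bounded. Apply this to $F=|\n f|^2$, and apply (\ref{divEq}) to $Y=\n|\n f|^2$. Bochner's formula then yields (\ref{BochnerEq}).

Let $\hat\varphi,\hat\psi$ be defined by the scalar product $\la K,K'\ra+\la A_K,A_{K'}\ra$ on $\fn$, which is positive definite at every point. Their derivatives are uniformly bounded, because $\n_XA_K=R(X,K)$. Consider
\[ F_0=\psi-\hat\psi\le0,\qquad F_1=(\hat\psi-\hat\varphi)+(\hat\varphi+\log N).\]
In $F_0$ we use the same basis in both terms. The first bracket of $F_1$ is normalised as after Lemma \ref{filtLem}. In the second we use a basis of $\fn$ of unit volume for $\nu$, which makes it independent of the scale of $\nu$. So $F_0$ and $F_1$ are natural.

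The gradient of $F_1$ is bounded. On each set $\{F_0\ge-L\}$ the two scalar products on $\fn$ are uniformly equivalent, so there the derivatives of $\psi$ and $F_0$ are bounded. By Lemma \ref{psiLem}, $\la\n F_0,\n f\ra$ is bounded on the whole free set. We can thus apply (\ref{cobEq}) to smooth truncations of $F_0$ and $F_1$ and use dominated convergence. Adding the two results gives the equality in (\ref{driftEq}).

For the inequality take $Y=\eta(F_0)\n\psi$, where $\eta:\R\to[0,1]$ is smooth, non-decreasing and zero near $-\infty$. Since $\la\n F_0,\n\psi\ra\ge-\frac14|\n\hat\psi|^2$, equation (\ref{divEq}) gives
\[ \int\eta(F_0)\,\Delta\psi\,dm\le\int\eta(F_0)\la\beta,\n^2f\ra\,dm+C\sup\eta' .\]
Let $\eta\to1$ pointwise with $\sup\eta'\to0$. As $\Delta\psi\ge0$, Fatou's lemma proves Claim 1.

\claim2 If $M_0$ is large enough, then $\int|\n\eta|^2\ge c\int\eta^2$ for all $\eta\in H^1_0(E)$. Moreover, $\int_E\log N<\infty$.

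If the first statement fails, there are $\eta_j$ with supports tending to infinity, $\int\eta_j^2=1$ and $\int|\n\eta_j|^2\to0$. Claim 1 with $\theta_j=\eta_j^2$ and $u_j=1$ gives $0<\Lambda\int b\,dm\le\int\Delta\psi\,dm\le0$, which is absurd. Now apply the inequality to truncations of the distance from $M_0$. These lie in $H_0^1(E)$ because the volume is finite. So the distance is square integrable, and $\log N$ grows at most linearly with it. This proves Claim 2.

\medskip
Let $x$ be far out, and put $u=G_x=e^{-f}$ and $T=\log N(x)$. We work in the component of $E$ containing $x$. Testing $-\Delta u=\delta_x$ against functions of $u$ gives
\begin{equation}\label{fluxEq}
\int\eta(\log u)\,|\n f|^2u\,d\vol=\int_\R\eta(s)\,ds
\end{equation}
for bounded $\eta$ of compact support. Let $E'$ be the set of points at distance at least $100\e$ from $x$ and from $M_0$.

\claim3 Each set $\{s\le\log u\le s+1\}$ has mass at most $C$ for the measure $u\,d\vol$. We have $u\le CN$ on $E'$, $u\le C$ within distance $100\e$ of $M_0$, and $u\ge ce^T$ on $B(x,100\e)$. For fixed $L$, the mass of $\{\log u\ge T-L\}$ is bounded independently of $x$.

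The first statement follows from (\ref{fluxEq}) and Claim 2, applied to $\eta(\log u)\sqrt u$ with a bump function $\eta$. For $y\in E'$, the Harnack inequality then gives $u(y)\,\vol B(y,\e)\le C$. So $u(y)\le CN(y)$ by (\ref{countEq}). By the maximum principle, $u\le C$ near $M_0$, and $u\le Ce^T$ outside $B(x,100\e)$.

The lift $u\circ\exp_x$ is positive and superharmonic, with at least $e^T$ unit poles in $\bB_{2\e}$. Hence it is at least $ce^T$ on $\bB_{100\e}$. By the weak Harnack inequality its integral over $\bB_{200\e}$ is at most $Ce^T$. Each point of $B(x,100\e)$ has at least $e^T$ preimages there, so this ball has bounded mass. The rest of $\{\log u\ge T-L\}$ is covered by a bounded number of the sets in the first statement. This proves Claim 3.

\medskip
Put $s_0=\frac12\log T$ and $s_1=T-L$, with $L$ large and fixed. Let $\eta$ vanish outside $[s_0,s_1]$, equal $1$ on $[s_0+1,s_1-1]$, and be affine on the two remaining intervals. Put
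\[ Z=\int\eta(\log u)\,u\,d\vol,\qquad\theta=\eta(\log u)/Z .\]
By Claim 3, for large $T$ the support of $\theta$ lies in $E'\cap\{N\ge c\sqrt T\}$. It therefore tends to infinity with $x$, and $|\n f|\le C$ on it. Now (\ref{fluxEq}) gives $Z\ge cT$, and (\ref{thetaEq}) follows. Also $\int u\le Z+C\sqrt T$, because the volume is finite. So $p_x-\theta u\,d\vol\to0$ in total variation. It suffices to study the measures $m$ obtained from these $\theta$ and $u$.

\claim4 $\displaystyle\int|\n f|^2dm\le-\int\la\n\log N,\n f\ra\,dm$.

Let $\Phi=\log(u/N)$. The vector field $\eta(\log u)\Phi\,\n u$ and its divergence are integrable, by Claim 2. Integration by parts gives
\[ \int\eta(\log u)\la\n\Phi,\n f\ra\,u\,d\vol=\int\eta'(\log u)\,\Phi\,|\n f|^2u\,d\vol .\]
Where $\eta'=-1$ we have $\Phi\le C$, so by (\ref{fluxEq}) this region contributes at least $-C$. Where $\eta'=1$ we have $\Phi\ge-\log N$ and $|\n f|^2u\le C\sqrt T$, so by Claim 2 it contributes at least $-C\sqrt T$. Dividing by $Z\ge cT$ and passing to the limit proves Claim 4.

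\medskip
Put $I=\int\la\beta,\n^2f\ra\,dm$. We have shown that $\int\Delta\psi\,dm\le I$ and $\int|\n f|^2dm\le I$. Using (\ref{BochnerEq}) and $|\beta|^2=b$, we obtain
\[ \int\Big(|\n^2f-\Lambda\beta|^2+\Lambda(\Delta\psi-\Lambda b)\Big)dm
=\Lambda\Big(\int|\n f|^2dm+\int\Delta\psi\,dm-2I\Big)\le0 .\]
Both terms of the integrand are non-negative, so they vanish at the origin almost surely. They are natural. Hence, almost surely, they vanish almost everywhere in $\bB_\e$, and by continuity at all its free points.\qed

\section{Cusps of quaternionic K\"ahler manifolds}\label{QKSec}
Let $(M,g,Q)$ be a quaternionic K\"ahler manifold of dimension $4n$ and negative scalar curvature. For $n=1$ this means that $g$ is Einstein and that the Weyl tensor vanishes on $Q=\Lambda^2_+$. We normalise $\Lambda=4(n+2)$. Let $(J_1,J_2,J_3=J_1J_2)$ be a local frame of $Q$, and put $J_0=\mathrm{Id}$ and $\omega_\alpha=g(J_\alpha\cdot,\cdot)$.

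The curvature tensor is the sum of that of $\bH H^n$ and a tensor of hyper-K\"ahler type \cite[Chapter 14]{B}. It follows that $R$ is invariant under each $J_\alpha$, that the $Q$-component of $R(X,Y)$ is $2\sum\omega_\alpha(X,Y)J_\alpha$, and that
\begin{equation}\label{JacobiEq}
\sum_{\alpha=0}^3\la R(Y,J_\alpha X)J_\alpha X,Y\ra=-4|Y|^2-8|Y_{\bH X}|^2\qquad(|X|=1).
\end{equation}
Here $Y_{\bH X}$ is the projection of $Y$ to the quaternionic line through $X$.

For a Killing field we write $A_K=B_K-2\mu_K$, where $B_K$ commutes with $Q$ and $\mu_K\in\Gamma(Q)$ is the moment map \cite{GL}. We identify $Q$ with $\R^3$ by means of the frame. The $Q$-component of $\n_XA_K=R(X,K)$ is
\begin{equation}\label{muEq}
\n_X\mu_K=\sum\la J_\alpha K,X\ra J_\alpha .
\end{equation}
If $[K,K']=0$, then $R(K,K')=[A_K,A_{K'}]$, and hence
\begin{equation}\label{commEq}
\omega_\alpha(K,K')=4(\mu_K\times\mu_{K'})_\alpha .
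\end{equation}
When a single field $K$ is considered, we put $r=|\mu_K|$ and choose the frame so that $\mu_K=rJ_1$. Then $\n r^2=2rJ_1K$ and $\n|K|^2=-2A_KK$.

\begin{Lem}\label{qLem}
Let $K$ be a Killing field, $q>0$ a constant and $W=|K|^2-qr^2$.
\begin{enumerate}
\item[(i)] At a point where $r>0$, $W=0$ and $dW=0$, we have $A_K=-qrJ_1$ on $\spn\{K,J_1K\}$ and $A_K=(q-4)rJ_1$ on $\spn\{J_2K,J_3K\}$. The trace of $\n^2W$ over $\bH K$ is $2(q-4)(q-8)r^2$.
\item[(ii)] If $W\equiv0$, then $|B_KX|^2=(q-4)r^2|X|^2$ for all $X\perp\bH K$.
\end{enumerate}
\end{Lem}

\pf We have
\begin{align*}
\n^2|K|^2(X,X)&=2|A_KX|^2-2\la R(K,X)X,K\ra,\\
\n^2r^2(X,X)&=2\sum\omega_\alpha(K,X)^2+2r\la J_1A_KX,X\ra .
\end{align*}
By (\ref{JacobiEq}), the trace of $\n^2W$ over $\bH X$, for $|X|=1$, is therefore
\[ 8|B_KX|^2+32r^2+8|K|^2+16|K_{\bH X}|^2-q\,(6|K_{\bH X}|^2+16r^2).\]
This gives (ii). In case (i), $dW=0$ means $A_KK=-qrJ_1K$, that is $B_KK=-(q-2)rJ_1K$. All assertions follow, since $B_K$ commutes with $Q$.\qed

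We describe the c-map in the form in which it will appear, see \cite{ACD,CHM}. Let $\sigma$ be a constant symplectic form on $\R^{2n}$. Locally, a \emph{projective special K\"ahler manifold} is a complex manifold $\bar M$ of dimension $n-1$ with a holomorphic immersion $[\Omega]:\bar M\to P(\C^{2n})$ of the following kind. The vector $\Omega$ and its first derivatives span a Lagrangian subspace $H^{3,0}\oplus H^{2,1}$. Here $H^{3,0}=\C\Omega$, the summands are orthogonal for the Hermitian form $i\sigma(v,\bar v)$, and this form is definite on them, with opposite signs.

The \emph{Weil metric} $G$ at a point of $\bar M$ is the scalar product on $\R^{2n}$ for which $H^{3,0}$, $H^{2,1}$ and their conjugates are Hermitian orthogonal, and $|v|_G^2=|\sigma(v,\bar v)|$ on each of them. The metric of $\bar M$ is $\bar g(X,X)=|(\partial_X\Omega)^{2,1}|_G^2/|\Omega|^2_G$. The Ferrara--Sabharwal metric on $\bar M\times\R^{>0}\times\R^{2n+1}$ is
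\begin{equation}\label{FSEq}
g_{FS}=\bar g+\frac{d\rho^2+\vartheta^2}{4\rho^2}+\frac{G}{4\rho},
\end{equation}
where $\vartheta$ is the standard contact form on $\R^{2n+1}$ with $d\vartheta=\sigma$. In our normalisation, a \emph{c-map space} is a manifold with the metric $\frac12g_{FS}$.

\begin{Th}\label{mainThm}
Let $M$ be a quaternionic K\"ahler cusp of negative scalar curvature and dimension $4n\ge4$. Then almost every limit of $M$ is locally isometric to $\bH H^n$ or to a c-map space. In particular, there is a sequence of points tending to infinity along which the local covers of $M$ converge smoothly to such a space.
\end{Th}

The proof consists of two propositions.

\begin{Prop}\label{modelProp}
A quaternionic K\"ahler cusp model is locally isometric to $\bH H^n$, or else the centre of $\fn$ contains a field $K\ne0$ with $|K|^2=8|\mu_K|^2$ everywhere.
\end{Prop}

\pf Put $t=f/\sqrt{\Lambda b}$, $\xi=\n t$ and $S=\n\xi$. Then $|\xi|=1$, and $S$ is a constant positive multiple of $\beta$. Let $a$ be its largest eigenvalue. The eigenspace is spanned by the last term $V$ of the filtration, which is central. We identify $V$ with this eigenspace at each point. Since $\xi$ commutes with $\fn$, we have $A_K\xi=SK$ for all $K\in\fn$.

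\claim1 For $K\in V$ we have $A_KV\subset\cH$ and $A_K\cH\subset V$. Moreover,
\begin{equation}\label{muxiEq}
a\,(\mu_K)_\alpha=\la J_\alpha K,\xi\ra .
\end{equation}
Finally $a\ge2$, with equality only if $J_1\xi,J_2\xi,J_3\xi\in V$.

The first inclusion follows from (\ref{KoszulEq}). The second follows from the vanishing of the last two sums in (\ref{psiEq}). As the first sum vanishes too, $A_K$ only pairs eigenspaces of $S$ whose eigenvalues add up to $a$. Thus $SA_K+A_KS=aA_K$. From $\mathcal L_\xi K^\flat=2aK^\flat$ we get $\mathcal L_\xi dK^\flat=2a\,dK^\flat$, and so $\n_\xi A_K=aA_K$. Comparison with (\ref{muEq}) gives (\ref{muxiEq}).

The distributions spanned by the $\fn_s$ are parallel along $\xi$, because $\n_\xi K=SK$. Hence $\n_\xi S=0$ and $R(\cdot,\xi)\xi=-S^2$. Now (\ref{JacobiEq}) gives $12=\sum_{\alpha=1}^3|SJ_\alpha\xi|^2\le3a^2$. This proves Claim 1.

\medskip
Each point defines two quadratic forms on $V$, namely $h(K)=|K|^2$ and $p(K)=|\mu_K|^2$. By analyticity it is enough to prove the proposition on some open set. So we may assume that the eigenvalues of $p$ relative to $h$ have constant multiplicities.

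\claim2 If $K$ is an eigenvector at a point, with eigenvalue $1/q>0$, then $d(|K|^2-q|\mu_K|^2)=0$ at that point. Hence the eigenvalues are constant.

By (\ref{muxiEq}), the eigenvector equation says that the $V$-component of $J_1\xi$ is $-aK/(qr)$. By (\ref{commEq}), $J_1K$ is orthogonal to $\fn$, so it lies in $\cH$. Since $A_K$ commutes with $J_1$, we have $A_KJ_1\xi=aJ_1K$. By Claim 1, the $\cH$-component of this equation is $A_KK=-qrJ_1K$. This proves Claim 2.

\medskip
Suppose first that $p$ is positive definite. Let $q_-\le q_+$ be the extreme values of $h/p$, which are constant. Apply Lemma \ref{qLem} (i) to corresponding eigenvectors at a point. The function $W$ has a maximum there for $q_+$ and a minimum for $q_-$. So $q_+\le8$ and $q_-\notin(4,8)$. By (\ref{muxiEq}), $q_-\ge a^2$. If $a>2$, it follows that $h=8p$, and we are done.

If $a=2$, then $V=\spn\{J_\alpha\xi\}$, because $\dim V\le3$. Hence $h=4p$, and $\xi=J_1K/|K|$ for every non-zero $K\in V$. Lemma \ref{qLem} (ii) gives $A_K=-2rJ_1$ on $(\bH\xi)^\perp$. Using (\ref{muEq}) we find $S=\mathrm{Id}$ on this space. So $\cH=\R\xi$ and $[\fn,\fn]\subset V$. By (\ref{KoszulEq}),
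\[ \la[Z,Z'],K\ra=-2|K|\la J_1Z,Z'\ra\qquad(Z,Z'\perp\bH\xi).\]
Thus $\fn$ is the quaternionic Heisenberg algebra with its standard metric $h_1+h_2$, and $g=dt^2+e^{2t}h_1+e^{4t}h_2$. This is $\bH H^n$ in horospherical coordinates.

It remains to treat the case where $p$ has a kernel $V_0\ne0$ at each point.

\claim3 In this case $h-8p$ is indefinite, and $d(h-8p)=4\eta^\flat\otimes(h-8p)$ for a vector field $\eta$.

We work at one point. Let $0\ne K\in V_0$. Then $A_K$ commutes with $Q$, and $J_\alpha K\in\cH$ by (\ref{commEq}). The vector $A_KK\in\cH$ satisfies $\la A_KK,\xi\ra=-a|K|^2$. Put $\eta=-A_KK/|A_KK|$. As $J_\alpha A_KK=A_KJ_\alpha K\in V$, the vectors $K_\alpha=-2J_\alpha\eta$ belong to $V$.

By (\ref{commEq}), $\mu_{K_1}\times\mu_{K_2}=J_3$, and cyclically. So $\mu_{K_\alpha}=\pm J_\alpha$, with a common sign. Equation (\ref{muxiEq}) shows that the sign is positive and that
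\begin{equation}\label{etaEq}
A_KK=-2|K|^2\eta .
\end{equation}
Since $J_\alpha V_0\subset\cH$ and $K_3=J_1K_2$, and cyclically, the space $V_1=\spn\{K_\alpha\}$ is the orthogonal complement of $V_0$ in $V$. In particular $\eta$ does not depend on $K$. We have $h=4p$ on $V_1$, so $h-8p$ equals $h$ on $V_0$ and $-h$ on $V_1$.

We check the derivative block by block. On $V_0$ we have $dp=0$, and $dh=4\eta^\flat\otimes h$ by (\ref{etaEq}). On $V_1$ we have $dp=4\eta^\flat\otimes p$ by (\ref{muEq}), and $dh=4\,dp$ by Claim 2. For the mixed block, note that $A_K\eta\in V$ has no $V_1$-component, because $J_\alpha A_K\eta=-\frac12A_KK_\alpha\in\cH$ for all $\alpha$. Polarising (\ref{etaEq}) then gives $A_K\eta=2K$. Therefore
\[ \n\la K,K_\alpha\ra=-2A_KK_\alpha=8J_\alpha K=8\,\n\la\mu_K,\mu_{K_\alpha}\ra .\]
This proves Claim 3.

\medskip
By Claim 3 the null cone of $h-8p$ in $V$ is independent of the point. Any non-zero null vector is a field of the required kind.\qed

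We call an Einstein manifold \emph{extendable} if there is a constant $C$ with the following property. For every unit tangent vector and every $\ell>0$, a neighbourhood of its base point is isometric to an open subset of a simply connected Einstein manifold with $|R|+|\n R|\le C$, in which the corresponding geodesic exists up to time $\ell$. Every limit of an Einstein cusp is extendable. To see this, pull back the metric by Fermi coordinates along the approximating geodesics and pass to a subsequence.

\begin{Prop}\label{cmapProp}
Let $M$ be a connected extendable quaternionic K\"ahler manifold with a Killing field $K\ne0$ such that $|K|^2=8|\mu_K|^2$. Then $M$ is locally a c-map space. If $M$ is also complete and simply connected, it is the c-map space of a complete projective special K\"ahler manifold.
\end{Prop}

\pf Since $|\n r|=\sqrt8\,r$ where $r>0$, the function $r$ has no zeros. Put $t=(\log r)/\sqrt8$, $\xi=\n t=J_1K/|K|$ and $S=\n\xi$. By Lemma \ref{qLem}, $B_K^2=-4r^2$ on $(\bH K)^\perp$. This space therefore splits into $\cE=\ker(B_K-2rJ_1)$ and $\cF_1=\ker(B_K+2rJ_1)=J_2\cE$. Put $\cF_0=\spn\{J_2\xi,J_3\xi\}$ and $\cF=\cF_0\oplus\cF_1$. Lemma \ref{qLem} and (\ref{muEq}) give
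\[\begin{array}{c|ccccc}
&\R\xi&\R K&\cF_0&\cF_1&\cE\\\hline
A_K&-8rJ_1&-8rJ_1&4rJ_1&-4rJ_1&0\\
\n^2r&8r&8r&4r&4r&0\\
S&0&2\sqrt2&\sqrt2&\sqrt2&0
\end{array}\]
Let $\mathcal J$ be the complex structure on $\cF$ which equals $-J_1$ on $\cF_0$ and $J_1$ on $\cF_1$. For $\vartheta=K^\flat/|K|^2$ the table gives
\begin{equation}\label{sigmaEq}
\sigma:=d\vartheta=-r^{-1}g(\mathcal J\cdot,\cdot)|_\cF .
\end{equation}
Hence $\ker\vartheta\cap\ker\sigma=\R\xi\oplus\cE$ is integrable.

\claim1 The flow of $\xi$ preserves $K$, $\cE$ and $\cF$. In time $s$ it preserves lengths in $\cE$ and multiplies lengths in $\cF$ by $e^{\sqrt2s}$.

For $Y\perp\bH K$ we differentiate $A_KK=-8r\n r$ and obtain
\[ R(Y,K)K=-8r\n_Y\n r-A_K^2Y=-|K|^2S^2Y .\]
On $(\bH K)^\perp$ this operator commutes with $J_1$. As $R$ is $J_1$-invariant, $R(Y,\xi)\xi=-S^2Y$. By the Riccati equation, $(\n_\xi S)Y=0$. The splitting of $\bH K$ is parallel along $\xi$, because $\xi$ and $J_1$ are. So $\n_\xi S=0$. Vector fields invariant under the flow satisfy $\n_\xi Z=SZ$, and $K$ is one of them. This proves Claim 1.

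\claim2 There are local coordinates in which
\begin{equation}\label{normalEq}
g=dt^2+g_0+rG+8r^2\vartheta^2\quad\mbox{on}\quad\R\times\bar M\times\R^{2n+1}.
\end{equation}
Here $g_0$ is a metric on a leaf $\bar M$ of $\cE$, the form $\sigma$ is constant on $\R^{2n}$, and $G$ is a family of constant scalar products on $\R^{2n}$ parametrised by $\bar M$.

The projections onto the above distributions are polynomial in $\xi$, $J_1$ and $A_K/r$. So their first two covariant derivatives are bounded in terms of $R$ and $\n R$. The integral curves of $\xi$ are geodesics. By extendability and analytic continuation we can follow them backwards for any time, with uniform bounds. Along them $r\to0$.

Let $X,Y\in\cE$ and $Z,Z'\in\cF$ be invariant under the flow. By Claim 1, the functions $(\mathcal L_Zg)(X,Y)$ and $\la[Z,Z'],X\ra$ are constant along it. They are bounded by $C|X||Y||Z|$ and $C|X||Z||Z'|$, which tend to zero. So they vanish. It follows that $\R K\oplus\cF$ is integrable and that $\R\xi\oplus\cE$ is totally geodesic. As $S$ vanishes on the latter, $g$ has the form (\ref{normalEq}). So far, $G$ is only a family of metrics, independent of $t$, on the local leaf space $F$ of $\ker\sigma$.

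By the equations of Gauss and O'Neill, the curvature of $rG$ stays bounded as $r\to0$. So each $G$ is flat. For a vector field $X$ on $\bar M$ and $Z\in\cF$ put $T_XZ=(\n_ZX)^\cF$. This endomorphism is symmetric, and $\partial_XG=2G(T_X\cdot,\cdot)$. Both $T_X$ and $\mathcal J$ define endomorphism fields on $F$ which are independent of $t$. Their covariant derivatives along $F$ are bounded with respect to $rG$. With respect to $G$ they are thus $O(\sqrt r)$, and so they vanish. Hence all the metrics $G$ have the same flat Levi-Civita connection, and $\sigma$ is parallel for it. Affine coordinates on $F$ prove Claim 2.

\claim3 The line spanned by $\Omega=(J_2+iJ_3)\xi$ makes $\bar M$ a projective special K\"ahler manifold, with Weil metric $G$ and $\bar g=2g_0$.

Along $\bar M$ we identify $\cF$ with $\R^{2n}$. The coordinate derivative is then $\partial_X=\n^\cF_X-T_X$, where $\n^\cF$ is the projected connection. For $X\in\cE$ we have $\n_X\xi=0$ and $\n_XJ_1=0$, so $\n_X\Omega\in\C\Omega$. For $Z\in\cF$ and $\alpha=2,3$,
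\[ \la T_XJ_\alpha\xi,Z\ra=\la\n_ZX,J_\alpha\xi\ra=-\la X,J_\alpha SZ\ra=\sqrt2\la J_\alpha X,Z\ra .\]
Therefore
\[ \partial_X\Omega\equiv-\sqrt2\,(J_2+iJ_3)X\pmod{\C\Omega}.\]
The right-hand side is injective in $X$ and complex linear with respect to $J_1$. So $[\Omega]$ is a holomorphic immersion.

The spaces $H^{3,0}$ and $H^{2,1}$ are the $(-i)$-eigenspaces of $J_1$ in $\cF_0\otimes\C$ and $\cF_1\otimes\C$. They are eigenspaces of $\mathcal J$ in these summands, with opposite eigenvalues. By (\ref{sigmaEq}), their sum is Lagrangian, the Hermitian form has the required signs, and $G$ is the Weil metric. The formula for $\partial_X\Omega$ gives $\bar g=2g_0$. This proves Claim 3.

\medskip
With $\rho=1/(8r)$, equation (\ref{normalEq}) becomes $2g=g_{FS}$.

Finally, let $M$ be complete and simply connected. A maximal leaf of $\cE$ is totally geodesic, and hence complete. The flat symplectic bundle $\cF$ and the line $\C\Omega$ are globally defined along it. So its universal cover is a complete projective special K\"ahler manifold. The associated c-map space is simply connected, and it is complete by \cite{CHM}. Both metrics being analytic, our local isometry extends to a global one.\qed

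\noindent{\it Proof of Theorem \ref{mainThm}:\ \ } Every limit is an extendable quaternionic K\"ahler metric on a ball. By Theorem \ref{EinsteinThm}, almost every limit is a cusp model near the origin. By analyticity, the conclusion of Proposition \ref{modelProp} holds on the whole ball. Proposition \ref{cmapProp} finishes the proof.\qed

\begin{Cor}
Let $M$ be as in Theorem \ref{mainThm}. If $n=1$, almost every limit is real or complex hyperbolic. If $n\ge2$ and the sectional curvature is bounded above by a negative constant, almost every limit is quaternionic hyperbolic.
\end{Cor}

\pf The c-map space of a point is the complex hyperbolic plane. For $n\ge2$, a plane spanned by $\xi$ and a vector of $\cE$ has zero curvature.\qed

\noindent{\bf Remark:} Both alternatives of Theorem \ref{mainThm} occur already for locally symmetric manifolds. The passage to a limit cannot be omitted. The ends in \cite{CRT} carry the one-loop deformed metric, which approaches the undeformed one only at infinity.

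\section{Application to cocompact isometry groups}
For a cocompact group, the integration in Theorem \ref{EinsteinThm} can be replaced by the maximum principle. This is a pointwise version of the argument in \cite{BL}. It allows disconnected groups and singular orbits.

\begin{Th}\label{cocompactThm}
Let $M$ be a complete simply connected quaternionic K\"ahler manifold of negative scalar curvature. Suppose that its isometry group is not discrete and acts with compact quotient. Then $M$ is $\bH H^n$ or the c-map space of a complete projective special K\"ahler manifold.
\end{Th}

\pf We first find a closed cocompact group $L$ of isometries whose Lie algebra $\fg$ has nilradical $\fn\neq0$. The full isometry group will do, unless its Lie algebra is semisimple. In that case the algebra is not compact. Otherwise $\sum|K_i|^2$, for a basis orthonormal with respect to minus the Killing form, would be invariant and would have positive Laplacian at its maximum. So we can take for $L$ the normaliser of a minimal parabolic subalgebra.

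Let $\fr$ be the radical of $\fg$. An automorphism of $\fg$ preserves the Killing form of $\fg/\fr$. It also permutes the weights of $\fr$ on $\fr\otimes\C$, whose common kernel is $\fn$. Hence its determinant on $\fg/\fn$ is $\pm1$. By Lemma \ref{filtLem},
\begin{equation}\label{equivEq}
\psi(lx)=\psi(x)-\log|\det\mathrm{Ad}_l|\qquad(l\in L).
\end{equation}

Next we construct a harmonic function $e^{-f}$ such that $f$ transforms in the same way. The group $L$ acts freely and properly on the orthonormal frame bundle $P$, with compact quotient. The sum of the horizontal and vertical Laplacians on $P$ is elliptic and formally self-adjoint, and it descends to $P/L$. On $P/L$ it has a smooth positive stationary measure, which we average over $\mathrm O(4n)$. Lift this measure to $P$ by means of a right Haar measure on $L$. The density $u$ of the lift is positive, harmonic and $\mathrm O(4n)$-invariant, so it is a harmonic function on $M$. Its product with the length of the wedge product of a basis of $\fg$, regarded as vector fields on $P$, is $L$-invariant. Thus $f=-\log u$ satisfies (\ref{equivEq}). In particular, $f$ is $\fn$-invariant.

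Consequently the function
\[ \Theta=\tfrac12|\n f|^2+\Lambda(\psi-f) \]
is $L$-invariant. It tends to $-\infty$ at the points which are not free, so it attains its maximum at a free point. From $\Delta f=|\n f|^2$, Bochner's formula and Lemma \ref{psiLem}, we get
\[ \Delta\Theta-2\la\n f,\n\Theta\ra=|\n^2f-\Lambda\beta|^2+\Lambda(\Delta\psi-\Lambda b)\ge0 .\]
By the strong maximum principle, $\Theta$ is constant near that point. So an open subset of $M$ is a cusp model. By cocompactness $M$ is extendable. The theorem now follows from Propositions \ref{modelProp} and \ref{cmapProp} and analyticity.\qed

\noindent{\bf Remark:} The metric (\ref{FSEq}) is invariant under a solvable group acting transitively on the fibres over $\bar M$, and automorphisms of $\bar M$ lift to isometries. Hence the c-map space of the universal cover of any compact projective special K\"ahler manifold satisfies the hypotheses of Theorem \ref{cocompactThm}.

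\begin{thebibliography}{ACDM}
\bibitem[A]{A} D.V.\ Alekseevsky, {\it Classification of quaternionic spaces with a transitive solvable group of motions}, Math.\ USSR Izv.\ 9 (1975).
\bibitem[ACD]{ACD} D.V.\ Alekseevsky, V.\ Cort\'es and C.\ Devchand, {\it Special complex manifolds}, J.\ Geom.\ Phys.\ 42 (2002).
\bibitem[ACDM]{ACDM} D.V.\ Alekseevsky, V.\ Cort\'es, M.\ Dyckmanns and T.\ Mohaupt, {\it Quaternionic K\"ahler metrics associated with special K\"ahler manifolds}, J.\ Geom.\ Phys.\ 92 (2015).
\bibitem[ACM]{ACM} D.V.\ Alekseevsky, V.\ Cort\'es and T.\ Mohaupt, {\it Conification of K\"ahler and hyper-K\"ahler manifolds}, Commun.\ Math.\ Phys.\ 324 (2013).
\bibitem[BMW]{BMW} F.\ Baume, F.\ Marchesano and M.\ Wiesner, {\it Instanton corrections and emergent strings}, JHEP (2020).
\bibitem[B]{B} A.L.\ Besse, {\it Einstein manifolds}, Springer, 1987.
\bibitem[BL]{BL} C.\ B\"ohm and R.A.\ Lafuente, {\it Non-compact Einstein manifolds with symmetry}, J.\ Amer.\ Math.\ Soc.\ 36 (2023).
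\bibitem[Ce]{Ce} S.\ Cecotti, {\it Homogeneous K\"ahler manifolds and $T$-algebras in $N=2$ supergravity and superstrings}, Commun.\ Math.\ Phys.\ 124 (1989).
\bibitem[C1]{C1} V.\ Cort\'es, {\it Alekseevskian spaces}, Differential Geom.\ Appl.\ 6 (1996).
\bibitem[C2]{C2} V.\ Cort\'es, {\it A note on quaternionic K\"ahler manifolds with ends of finite volume}, arXiv:2205.13806.
\bibitem[CGR]{CGR} V.\ Cort\'es, A.\ Gil-Garc\'ia and M.\ R\"oser, {\it Quaternionic K\"ahler manifolds fibered by solvsolitons}, arXiv:2501.12225.
\bibitem[CHM]{CHM} V.\ Cort\'es, X.\ Han and T.\ Mohaupt, {\it Completeness in supergravity constructions}, Commun.\ Math.\ Phys.\ 311 (2012).
\bibitem[CRT]{CRT} V.\ Cort\'es, M.\ R\"oser and D.\ Thung, {\it Complete quaternionic K\"ahler manifolds with finite volume ends}, arXiv:2105.00727.
\bibitem[dWVP]{dWVP} B.\ de Wit and A.\ Van Proeyen, {\it Special geometry, cubic polynomials and homogeneous quaternionic spaces}, Commun.\ Math.\ Phys.\ 149 (1992).
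\bibitem[FS]{FS} S.\ Ferrara and S.\ Sabharwal, {\it Quaternionic manifolds for type II superstring vacua of Calabi--Yau spaces}, Nucl.\ Phys.\ B 332 (1990).
\bibitem[F]{F} K.\ Fukaya, {\it A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J.\ Differential Geom.\ 28 (1988).
\bibitem[GL]{GL} K.\ Galicki and H.B.\ Lawson, {\it Quaternionic reduction and quaternionic orbifolds}, Math.\ Ann.\ 282 (1988).
\bibitem[L]{L} J.\ Lauret, {\it Einstein solvmanifolds are standard}, Ann.\ of Math.\ 172 (2010).
\bibitem[LW]{LW} F.\ Ledrappier and X.\ Wang, {\it An integral formula for the volume entropy with applications to rigidity}, J.\ Differential Geom.\ 85 (2010).
\bibitem[LLW]{LLW} S.-J.\ Lee, W.\ Lerche and T.\ Weigand, {\it Emergent strings from infinite distance limits}, JHEP (2022).
\bibitem[N]{N} K.\ Nomizu, {\it On local and global existence of Killing vector fields}, Ann.\ of Math.\ 72 (1960).
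\bibitem[S]{S} W.\ Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}, Invent.\ Math.\ 22 (1973).
\end{thebibliography}
\end{document}
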